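\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[The simplex bound for coverings]{The simplex bound for coverings in hyperbolic space and the optimality of the 600-cell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Coxeter--Few--Rogers lower bound for the density of a covering by equal balls has long been conjectured to hold in all spaces of constant curvature. We prove it in hyperbolic space for every dimension and radius, and on spheres of every dimension for radii up to $\pi/6$. It follows that the 600-cell gives the unique optimal covering of $\Sp^3$ by 120 caps, and that the least density of a periodic covering of $\HH^3$ by equal balls or by horoballs is $1.2799\ldots$. We also show that the simplex bound for packings is monotone in the radius in every dimension.
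\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an $n$-simplex, $n\geq 2$, in an $n$-dimensional space of constant curvature. Denote its volume by $|T|$ and its solid angles by $\alpha_0,\ldots,\alpha_n$, normalized so that the full angle is $1$. We set
$$
\PP(T)=\frac{\alpha_0+\cdots+\alpha_n}{|T|}.
$$
Let $B_R$ be a ball of radius $R$, let $S_R$ be the regular simplex inscribed in it, and put
$$
\vartheta_n(R)=|B_R|\,\PP(S_R).
$$
In $\RR^n$ this number does not depend on $R$, and it is asymptotic to $n/(e\sqrt e)$. Coxeter, Few and Rogers \cite{CFR} proved that it is a lower bound for the density of every covering of $\RR^n$ by equal balls. By means of the Delaunay tiling, they reduced this \emph{simplex bound} to the inequality
\begin{equation}\label{main}
\PP(T)\geq \PP(S_R)\quad\text{for all $T$ inscribed in a sphere of radius at most $R$.}
\end{equation}

There is a companion result for packings. Put $\sigma_n(r)=|B_r|\,\PP(S)$, where $S$ is the regular simplex of edge $2r$. Rogers \cite{Rog} showed that no packing of equal balls in $\RR^n$ has density above this number. B\"or\"oczky \cite{Bor} extended the bound to the sphere $\Sp^n$ and to hyperbolic space $\HH^n$, with density measured in the Voronoi cells.

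The same extension of the covering bound is an old conjecture; see \cite{FT,BW,BJ}. For $n=2$ it is a theorem of L.~Fejes T\'oth \cite{FT}. For $n\geq3$ it has, to our knowledge, remained open in both geometries. B\"or\"oczky Jr.\ and Wintsche \cite{BW} obtained a lower bound of order $n$ on $\Sp^n$ for caps of radius at most of order $n^{-1/2}$, and Dalla, Larman, Mani-Levitska and Zong \cite{DLMZ} found the best covering of $\Sp^3$ by eight caps. The conjecture predicts the optimality of two well known configurations \cite{FT}: the covering of $\Sp^3$ associated with the 600-cell, and the covering of $\HH^3$ by horoballs associated with the tiling by regular ideal tetrahedra.

In $\HH^n$ density cannot be defined by exhaustion, so we use the two customary substitutes. The density of a covering by balls of radius $R$ \emph{in a Delaunay cell} is $|B_R|$ times the sum of the solid angles of the cell, divided by the volume of the cell. If a closed manifold $W=\HH^n/\Gamma$ is covered by $m$ balls of radius $R$, the density of this \emph{periodic} covering is $m|B_R|/|W|$.

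Our first result settles the conjecture in hyperbolic space.

\begin{theorem}\label{thm hyp}
Inequality \eqref{main} holds in $\HH^n$ for all $n\geq2$ and $R>0$, with equality only when $T$ is congruent to $S_R$. Consequently, a locally finite covering of $\HH^n$ by balls of radius $R$ has density at least $\vartheta_n(R)$ in each Delaunay cell, and every periodic covering satisfies
$$
\frac{m|B_R|}{|W|}\geq\vartheta_n(R).
$$
Equality forces the centers to lift to the vertices of a face-to-face tiling by copies of $S_R$.
\end{theorem}

For $n=4$ and one value of $R$, equality is attained by the honeycomb $\{3,3,3,5\}$. On the sphere we obtain a range of radii that does not depend on the dimension.

\begin{theorem}\label{thm sph}
Let $n\geq2$ and $0<R\leq\pi/6$. Then \eqref{main} holds in $\Sp^n$, and every covering of $\Sp^n$ by caps of radius $R$ has density at least $\vartheta_n(R)$. In particular, if $120$ caps of a common radius $R<\pi/2$ cover $\Sp^3$, then
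$$
\sin^2R\geq\frac{3(3-\sqrt5)}{16},
$$
with equality only when the centers are the vertices of a regular $600$-cell.
\end{theorem}

Our argument does not reach $R>\pi/6$, and we leave that part of the spherical conjecture open.

Next, let $W=\HH^n/\Gamma$ be a noncompact manifold of finite volume. Choose a horoball $H_a$, with stabilizer $\Gamma_a$, for each cusp. If the $\Gamma$-translates of these horoballs cover $\HH^n$, we speak of a \emph{periodic horoball covering}. Its density is $\sum_a|H_a/\Gamma_a|/|W|$. We write $S_\infty$ for the regular ideal simplex.

\begin{theorem}\label{thm horo}
Every periodic horoball covering of $\HH^n$ has density at least $\vartheta_n(\infty)=\lim_{R\to\infty}\vartheta_n(R)$. For $n=3$ this bound is
$$
\vartheta_3(\infty)=\frac{3\sqrt3}{4|S_\infty|}=1.2799\ldots
$$
It is attained, and every periodic covering of $\HH^3$ by equal balls has larger density.
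\end{theorem}

Our last result concerns $\sigma_n$. In hyperbolic space, this function was shown to be increasing by B\"or\"oczky and Florian \cite{BF} for $n=3$, and by Marshall \cite{Mar} for all sufficiently large $n$; see also \cite{Kel}. We remove the restriction on $n$.

\begin{theorem}\label{thm pack}
For every $n\geq2$, the function $\sigma_n(r)$ is strictly increasing in $\HH^n$ and strictly decreasing in $\Sp^n$.
\end{theorem}

Thus the limit of $\sigma_n(r)$ as $r\to\infty$ bounds the local density of all packings of equal balls in $\HH^n$.

Our setup resembles that of Gir\~ao, Pinheiro, Pinheiro and Rodrigues \cite{GPPR}. They contract a hypersurface by the homotheties of the Poincar\'e ball, follow a monotone quantity, and apply a Euclidean inequality to the limit. We contract the circumscribed sphere of a simplex, and the vertices with it. The Euclidean limit records the shape of the simplex, and monotonicity along the flow accounts for its size.

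For coverings the main step is a comparison with a regular simplex. In \cite{CFR}, inequality \eqref{main} comes from convexity and an average over the permutations of the vertices. In curved space the volume contributes a factor whose convexity has the wrong sign. We reverse that sign by passing to logarithmic coordinates, where Pr\'ekopa's theorem applies.

\section{Variation formulae for simplices}

Let $M$ be $\Sp^n$ or $\HH^n$, and let $\epsilon=\pm1$ be its curvature. On $\RR^{n+1}$ consider the form
$$
(x,y)=x_0y_0+\epsilon(x_1y_1+\cdots+x_ny_n).
$$
We identify $M$ with the component of $\{(x,x)=1\}$ that contains $o=(1,0,\ldots,0)$. The symbols $\sn,\cs,\tn$ stand for $\sin,\cos,\tan$ if $\epsilon=1$, and for $\sinh,\cosh,\tanh$ if $\epsilon=-1$. Then $(x,y)=\cs\operatorname{dist}(x,y)$, and the metric of $M$ is the restriction of $\epsilon(\ ,\ )$.

Let $T$ be inscribed in the sphere of radius $r$ about $o$, with $r<\pi/2$ if $\epsilon=1$. Its vertices are
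\begin{equation}\label{vertices}
v_i=(\cs r,\ \sn r\; e_i),\qquad i=0,\ldots,n,
\end{equation}
where $e_0,\ldots,e_n$ are affinely independent unit vectors of $\RR^n$. In the Poincar\'e ball, or in stereographic coordinates, $v_i$ is the point $\tn(r/2)e_i$. The flow $x\mapsto e^{-t}x$ of \cite{GPPR} therefore keeps the $e_i$ fixed and decreases $r$. We use $r$ as the parameter of the flow, and we call the simplex $T^e\subset\RR^n$ with vertices $e_i$ the \emph{Euclidean limit} of $T$.

Central projection onto $\{x_0=1\}$ takes $T$ to $(\tn r)T^e$, so
\begin{equation}\label{klein}
|T|=\tn^nr\int_{T^e}\left(1+\epsilon\tn^2r\,|y|^2\right)^{-\frac{n+1}{2}}dy.
\end{equation}
The Gram matrix $g_{ij}=(v_i,v_j)$ evolves according to
\begin{equation}\label{gram}
g_{ij}=1-\epsilon\sn^2r\; d_{ij},\qquad d_{ij}=\tfrac12|e_i-e_j|^2 .
\end{equation}
For a symmetric array $a_{ij}$ with positive off-diagonal entries, $\bar a$ and $\hat a$ denote the arithmetic and the geometric mean of those entries. We attach to the Euclidean limit the scale invariant quantity
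$$
\QQ(T^e)=\bar d/\hat d .
$$

We begin by recalling the classical Gaussian integrals for the volume and the angles. Put
\begin{align*}
D(g)&=\int_{\RR_+^{n+1}}\exp\Big(-\sum_{j,k}g_{jk}x_jx_k\Big)dx,\\
N_i(g)&=\int_{\RR_+^{n}}\exp\Big(-\epsilon\sum_{j,k\neq i}(g_{jk}-g_{ij}g_{ik})x_jx_k\Big)dx .
\end{align*}

\begin{proposition}\label{prop formula}
There is a constant $c_n>0$ such that
$$
\PP(T)=c_n\,\frac{N_0(g)+\cdots+N_n(g)}{D(g)}.
$$
\end{proposition}

\begin{proof}
Let $\Delta=|\det(v_0,\ldots,v_n)|$. Integrate $e^{-(x,x)}$ over the cone spanned by the $v_i$, once in the basis $v_i$ and once in polar coordinates. This gives
$$
\Delta\, D(g)=|T|\int_0^\infty \rho^ne^{-\rho^2}d\rho .
$$
The tangent cone of $T$ at $v_i$ is spanned by the vectors $w_j=v_j-g_{ij}v_i$, $j\neq i$. Their scalar products are $\epsilon(g_{jk}-g_{ij}g_{ik})$, and their parallelepiped has volume $\Delta$. Integrating $e^{-|w|^2}$ over this cone gives $\Delta\,N_i(g)=\pi^{n/2}\alpha_i$. The factor $\Delta$ cancels in $\PP(T)$.
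\end{proof}

When all the off-diagonal entries of $g$ equal $\gamma$, we write $D(\gamma)$ and $N(\gamma)$. The simplex $S_R$ corresponds to
\begin{equation}\label{gammaR}
\gamma_R=1-\epsilon\,\frac{n+1}{n}\sn^2R .
\end{equation}
For regular simplices we have two monotone quantities along the flow.

\begin{proposition}\label{prop monotone}
\leavevmode
\begin{itemize}
\item[(a)] The function $\PP(S_R)$ is strictly decreasing, for $R>0$ in $\HH^n$ and for $0<R\leq\pi/6$ in $\Sp^n$.
\item[(b)] The function $\gamma^{n/2}D(\gamma)$ is nondecreasing on $(0,1]$.
\end{itemize}
\end{proposition}

\begin{proof}
In $\HH^n$ the volume of $S_R$ increases with $R$, by \eqref{klein}. Two edges at a vertex make an angle with cosine $\gamma_R/(1+\gamma_R)$. This cosine increases with $R$, so the solid angles decrease.

In $\Sp^n$, the number $\gamma_R$ decreases with $R$ and stays in $(1/2,1)$. On this interval $D(\gamma)$ is strictly decreasing. The quadratic form in $N(\gamma)$ has coefficients $1-\gamma^2$ and $\gamma(1-\gamma)$, both decreasing, so $N(\gamma)$ is increasing. This proves (a).

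For (b), write $q(x)=|x|^2+\gamma\sum_{j\neq k}x_jx_k$. Since $\gamma\sum_{j\neq k}x_jx_k\leq n|x|^2$, we have
$$
-\gamma D'(\gamma)=\int\gamma\sum_{j\neq k}x_jx_k\,e^{-q}dx\leq\frac{n}{n+1}\int qe^{-q}dx=\frac n2D(\gamma).
$$
The last equality holds because $q$ is homogeneous of degree two in $n+1$ variables.
\end{proof}

The following proposition contains what we need from Euclidean geometry.

\begin{proposition}\label{prop euclid}
\leavevmode
\begin{itemize}
\item[(a)] The Euclidean limit satisfies $\bar d\leq (n+1)/n$.
\item[(b)] If a triangular face of $T^e$ has sides $a,b,c$ and opposite angles $A,B,C$, then
$$
(a-b)^2+(b-c)^2+(c-a)^2\leq16\,(3-2\cos A-2\cos B-2\cos C).
$$
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from $\sum_{i\neq j}d_{ij}=(n+1)^2-|e_0+\cdots+e_n|^2$.

For (b), let $E=3-2\cos A-2\cos B-2\cos C$. Then
$$
E=\Big(2\sin\frac A2-\cos\frac{B-C}{2}\Big)^2+\sin^2\frac{B-C}{2}\geq\sin^2\frac{B-C}{2}.
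$$
The triangle has circumradius at most $1$, so the law of sines gives
$$
(b-c)^2\leq4(\sin B-\sin C)^2=16\sin^2\frac A2\,\sin^2\frac{B-C}{2}\leq16E\sin^2\frac A2 .
$$
Now add the three inequalities of this form and use
$$
\sin^2\frac A2+\sin^2\frac B2+\sin^2\frac C2=1-2\sin\frac A2\sin\frac B2\sin\frac C2\leq1 .
$$
\end{proof}

We now compare $D$ and the $N_i$ with their values at a regular simplex. Pr\'ekopa's theorem \cite{Pre} states that if $F(u,y)$ is log-concave on $\RR^k\times\RR^l$, then $u\mapsto\int F(u,y)\,dy$ is log-concave. Applying it after an exponential change of variables is a familiar device; see, for instance, \cite{CFM}.

\begin{proposition}\label{prop D}
If all the $g_{ij}$ are positive, then $D(g)\leq D(\hat g)$.
\end{proposition}

\begin{proof}
Put $g_{jk}=e^{u_{jk}}$ and $x_j=e^{y_j}$. Then
$$
D(g)=\int_{\RR^{n+1}}\exp\Big(\sum_jy_j-\sum_{j,k}e^{u_{jk}+y_j+y_k}\Big)dy .
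$$
This integral is finite for every symmetric $u$ with zero diagonal, and the integrand is log-concave in $(u,y)$. Hence $\log D$ is concave in $u$. It is also invariant under permutations of the indices. The average of $u$ over all permutations has every off-diagonal entry equal to $\log\hat g$, and the claim follows.
\end{proof}

For the angles we use Jensen's inequality in the following form. Let $q$ and $q_0$ be quadratic forms on $\RR^n$, positive on $\RR^n_+\setminus\{0\}$, with $q_0$ invariant under permutations of the coordinates. Write $q_0-q=\sum b_{jk}x_jx_k$. Then
\begin{equation}\label{jensen}
\log\int_{\RR^n_+}e^{-q}dx\geq\log\int_{\RR^n_+}e^{-q_0}dx+\mu\sum_jb_{jj}+\nu\sum_{j\neq k}b_{jk}.
\end{equation}
Here $\mu,\nu>0$ are the means of $x_1^2$ and $x_1x_2$ for the probability measure on $\RR^n_+$ proportional to $e^{-q_0}dx$. They depend only on $q_0$. Below, a primed sum runs over ordered triples $(i,j,k)$ of distinct indices.

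\begin{proposition}\label{prop N hyp}
In $\HH^n$,
$$
\prod_{i=0}^nN_i(g)^{\frac1{n+1}}\geq N(\hat g),
$$
and equality holds only if $T$ is regular.
\end{proposition}

\begin{proof}
Replacing $x_j$ by $x_j/g_{ij}$, we get
$$
N_i(g)=\prod_{j\neq i}g_{ij}^{-1}\int_{\RR^n_+}\exp\bigg(-\Big(\sum_{j\neq i}x_j\Big)^2+\sum_{j,k\neq i}\frac{g_{jk}}{g_{ij}g_{ik}}x_jx_k\bigg)dx .
$$
The same formula holds for $N(\hat g)$, which belongs to a regular simplex since $\hat g>1$. Take its quadratic form as $q_0$ in \eqref{jensen}, and sum over $i$. The products in front of the integrals cancel, by the definition of $\hat g$. We are left with
$$
\sum_i\log\frac{N_i(g)}{N(\hat g)}\geq\mu\sum_{i\neq j}\Big(\frac1{g_{ij}^2}-\frac1{\hat g^2}\Big)+\nu\sideset{}{'}\sum\Big(\frac{g_{jk}}{g_{ij}g_{ik}}-\frac1{\hat g}\Big).
$$
Both sums on the right are nonnegative, by the inequality between the arithmetic and geometric means. The first vanishes only if all the off-diagonal $g_{ij}$ are equal.
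\end{proof}

On the sphere, the Euclidean limit provides a gain over the regular simplex.

\begin{proposition}\label{prop N sph}
In $\Sp^n$, if $r\leq\pi/6$, then
$$
\prod_{i=0}^nN_i(g)^{\frac1{n+1}}\geq \QQ(T^e)^{n/2}N(\bar g).
$$
\end{proposition}

\begin{proof}
Put $h_{ij}=1-g_{ij}=\sin^2r\;d_{ij}$, and let $\varphi^i_{jk}$ be the angle at $e_i$ of the Euclidean triangle $e_ie_je_k$. For distinct $i,j,k$, the law of cosines gives
$$
\frac{g_{jk}-g_{ij}g_{ik}}{\sqrt{h_{ij}h_{ik}}}=\frac{h_{ij}+h_{ik}-h_{jk}-h_{ij}h_{ik}}{\sqrt{h_{ij}h_{ik}}}=2\cos\varphi^i_{jk}-\sqrt{h_{ij}h_{ik}} .
$$
For $j=k$ the left-hand side equals $2-h_{ij}$. These are the coefficients of the quadratic form in $N_i(g)$ after $x_j$ is replaced by $x_j/\sqrt{h_{ij}}$. The substitution also produces the factor $\prod_{j\ne i} h_{ij}^{-1/2}$. For $N(\bar g)$ the corresponding coefficients are $1-\bar h$ and $2-\bar h$.

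Apply \eqref{jensen} and sum over $i$. The diagonal terms add up to $\mu\sum_{i\neq j}(h_{ij}-\bar h)=0$. In the primed sum we may replace $\bar h$ by $h_{jk}$. Hence
$$
\sum_i\log\frac{N_i(g)}{N(\bar g)}\geq\frac{n(n+1)}2\log\frac{\bar h}{\hat h}+\nu\sideset{}{'}\sum\Big(1-h_{jk}-2\cos\varphi^i_{jk}+\sqrt{h_{ij}h_{ik}}\Big).
$$
Consider a face of $T^e$ with sides $a,b,c$ and angles $A,B,C$. Its six ordered triples contribute
$$
2(3-2\cos A-2\cos B-2\cos C)-\frac{\sin^2r}{2}\left[(a-b)^2+(b-c)^2+(c-a)^2\right]
$$
to the primed sum. Since $\sin^2r\leq1/4$, this is nonnegative by Proposition \ref{prop euclid}(b). Finally, $\bar h/\hat h=\QQ(T^e)$.
\end{proof}

The last two propositions show that the densities themselves are monotone along the flow.

\begin{proposition}\label{prop theta3}
In $\HH^3$, the function $\vartheta_3(R)$ is strictly decreasing.
\end{proposition}

\begin{proof}
We use $\gamma=\gamma_R\in(1,\infty)$ as the variable, and primes denote $d/d\gamma$. The edge length $\ell$ and the dihedral angle $\theta$ of $S_R$ satisfy $\cosh\ell=\gamma$ and $\cos\theta=\gamma/(2\gamma+1)$. Put $\phi=\theta-\pi/3$ and $U=\sinh2R-2R$. Each solid angle equals $3\phi/(4\pi)$, and $|B_R|=\pi U$. Thus $\vartheta_3=3\phi U/|S_R|$.

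Schl\"afli's formula \cite{Mil} reads $|S_R|'=-3\ell\phi'$. Moreover,
$$
U'=\frac32\sqrt{\frac{3(\gamma-1)}{3\gamma+1}},\qquad \phi'=-\frac{U'}{P},\qquad\text{where } P=\frac{3\sqrt3}{2}(2\gamma+1)\sqrt{\gamma^2-1}.
$$
We shall also need
$$
q=\frac{P}{P'}=\frac{(2\gamma+1)(\gamma^2-1)}{w},\qquad w=4\gamma^2+\gamma-2 .
$$

Fix $\lambda>0$ and define
\begin{gather*}
H=\phi U-\frac\lambda3|S_R|,\qquad J=\phi-\frac{U+\lambda\ell}{P},\\
L=U+\lambda\ell-q\,(2U'+\lambda\ell').
\end{gather*}
Then $H'=U'J$ and $J'=P'L/P^2$. To differentiate $L$, we use
\begin{gather*}
w^2q'=8\gamma^4+4\gamma^3-3\gamma^2+4\gamma+5,\\
\frac{U''}{U'}=\frac{2}{(\gamma-1)(3\gamma+1)},\qquad\frac{\ell''}{\ell'}=-\frac{\gamma}{\gamma^2-1}.
\end{gather*}
The result is
$$
w^2L'=(2\gamma+1)(8\gamma+1)\sqrt{\gamma^2-1}\,(\lambda-\psi),
$$
where
\begin{gather*}
\psi=\frac{3\sqrt3\,p}{2(2\gamma+1)(8\gamma+1)(3\gamma+1)^{3/2}(\gamma+1)^{1/2}},\\
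p=32\gamma^4+83\gamma^3+57\gamma^2+10\gamma-2 .
\end{gather*}

We claim that $\psi$ is strictly decreasing. Indeed,
$$
\gamma(\gamma+1)\frac{\psi'}{\psi}=\left[\frac{\gamma+1}{2\gamma+1}+\frac{\gamma+1}{8\gamma+1}+\frac{3(\gamma+1)}{2(3\gamma+1)}+\frac12\right]-\frac{(\gamma+1)(4p-\gamma p')}{p}.
$$
The bracket is at most its value at $\gamma=1$, which is $77/36<9/4$. The last fraction exceeds $9/4$, because
$$
4(\gamma+1)(4p-\gamma p')-9p=44\gamma^4+41\gamma^3+63\gamma^2-2\gamma-14>0 .
$$

Say that a function has type $(-,+)$ if, for some $\gamma_0\in[1,\infty]$, it is negative on $(1,\gamma_0)$ and positive on $(\gamma_0,\infty)$. Define type $(+,-)$ in the same way. By the claim, $L'$ has type $(-,+)$. Since $L\to0$ as $\gamma\to1$, the functions $L$ and $J'$ have type $(-,+)$ as well. Since $J\to0$ as $\gamma\to\infty$, the functions $J$ and $H'$ have type $(+,-)$. Since $H\to0$ as $\gamma\to1$, so does $H$.

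Thus $\vartheta_3-\lambda$ has type $(+,-)$ for every $\lambda>0$. Taking $\lambda=\vartheta_3(R_1)$, we see that $\vartheta_3(R)<\vartheta_3(R_1)$ whenever $R>R_1$.
\end{proof}

For packings it is convenient to rescale the flow, so that the size is fixed and the curvature $K$ varies. Let $\sn_K$ be the solution of $f''+Kf=0$ with $f(0)=0$ and $f'(0)=1$. An \emph{orthoscheme} is a simplex $P_0\ldots P_m$ in which, for $0<j<m$, the subspaces spanned by $P_0,\ldots,P_j$ and by $P_j,\ldots,P_m$ are orthogonal. When $K>0$ we require it to lie in the open hemisphere centered at $P_0$.

Consider the function $s=\sn_K\operatorname{dist}(P_0,\cdot)$ on an orthoscheme. We call the numbers $a_j=s(P_j)$ its \emph{parameters}; they satisfy $0<a_1<\cdots<a_m$. Let $f(s)\,ds$ be the image of the volume measure under $s$.

\begin{proposition}\label{prop ortho}
Let two $m$-dimensional orthoschemes have the same parameters and curvatures $K_1<K_2$. Then their functions $f_1,f_2$ are positive on $(0,a_m)$ and vanish for $s>a_m$, and $f_2/f_1$ is strictly increasing on $(0,a_m)$.
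\end{proposition}

\begin{proof}
Polar coordinates at $P_0$ give
$$
f(s)=\frac{s^{m-1}}{\sqrt{1-Ks^2}}\,\Omega(s),
$$
where $\Omega(s)$ is the measure of the set of directions in which the orthoscheme reaches the level $s$. The quotient $(1-K_1s^2)/(1-K_2s^2)$ is strictly increasing. This settles the case $m=1$, and we continue by induction.

Let $m\geq2$. The edge $P_0P_1$ is perpendicular to the facet opposite $P_0$. Suppose that a ray from $P_0$ makes an angle $\beta$ with this edge and meets that facet at the level $s$. The tangent rule for right triangles gives
$$
\cos^2\beta=\frac{a_1^2(1-Ks^2)}{s^2(1-Ka_1^2)} .
$$
Equivalently,
$$
\frac{\sin\beta}{\sqrt{K^*}}=\chi(s),\qquad\text{where }K^*=\frac1{1-Ka_1^2},\quad\chi(s)=\sqrt{1-a_1^2/s^2}.
$$
The function $\chi$ does not depend on $K$, and $K^*$ is strictly increasing in $K$.

The vertex figure at $P_0$ is a spherical orthoscheme whose first vertex is the direction of $P_1$. Rescale it to have curvature $K^*$. Its parameters are then $\chi(a_2),\ldots,\chi(a_m)$, whatever the value of $K$. Let $f^*$ be its density function, and set $\chi(s)=0$ for $s\leq a_1$. Then
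$$
\Omega(s)=(K^*)^{\frac{m-1}2}\int_{\chi(s)}^{\chi(a_m)}f^*(u)\,du
$$
for $s<a_m$, and $\Omega(s)=0$ for $s>a_m$.

By the induction hypothesis, $f_2^*/f_1^*$ is increasing. Up to a constant factor, $\Omega_2(s)/\Omega_1(s)$ is the mean of this function over $(\chi(s),\chi(a_m))$ with respect to $f_1^*du$. Hence $\Omega_2/\Omega_1$ is nondecreasing, and the proposition follows.
\end{proof}

\section{Proofs of the theorems}

We first prove \eqref{main} in $\HH^n$. Let $T$ be inscribed in a sphere of radius $r\leq R$. By Propositions \ref{prop formula}, \ref{prop D} and \ref{prop N hyp}, and the inequality between the arithmetic and geometric means,
$$
\PP(T)\geq(n+1)c_n\frac{N(\hat g)}{D(\hat g)} .
$$
From \eqref{gram}, \eqref{gammaR} and Proposition \ref{prop euclid}(a) we get $1<\hat g\leq\bar g\leq\gamma_R$. The right-hand side above is therefore $\PP(S_{R'})$ for some $R'\leq R$. By Proposition \ref{prop monotone}(a), it is at least $\PP(S_R)$. If equality holds, then $T$ is regular and $R'=R$.

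Next we prove \eqref{main} in $\Sp^n$ for $r\leq R\leq\pi/6$. For $i\neq j$, the numbers $h_{ij}=1-g_{ij}$ lie in $(0,1/2]$, since $d_{ij}\leq2$. Propositions \ref{prop D} and \ref{prop monotone}(b) give
$$
D(g)\leq D(\hat g)\leq(\bar g/\hat g)^{n/2}D(\bar g).
$$
Combining this with Propositions \ref{prop formula} and \ref{prop N sph}, we obtain
\begin{equation}\label{sphere}
\PP(T)\geq\left(\QQ(T^e)\,\frac{\hat g}{\bar g}\right)^{n/2}(n+1)c_n\frac{N(\bar g)}{D(\bar g)} .
\end{equation}
The function $\log(x/(1-x))$ is strictly concave on $(0,1/2]$. Hence $\hat h/\hat g\leq\bar h/\bar g$, with equality only if $T$ is regular; this is Ky Fan's inequality \cite{BB}. As $\QQ(T^e)=\bar h/\hat h$, the first factor in \eqref{sphere} is at least $1$.

By Proposition \ref{prop euclid}(a) we have $\gamma_R\leq\bar g<1$. So the rest of the right-hand side of \eqref{sphere} is $\PP(S_{R'})$ for some $R'\leq R$. Proposition \ref{prop monotone}(a) now gives \eqref{main}, again with equality only when $T$ is congruent to $S_R$.

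We turn to the statements about coverings in Theorems \ref{thm hyp} and \ref{thm sph}, following \cite{CFR}. Let $X\subset M$ be a locally finite set such that the balls of radius $R$ about its points cover $M$. Consider the balls $B$ with no point of $X$ in their interior. They have radius at most $R$, because their centers are covered. The $n$-dimensional convex hulls of the sets $X\cap\partial B$ are the Delaunay cells, and they form a locally finite face-to-face tiling of $M$ \cite{BJ,DB}. The points of $X$ in a cell are exactly its vertices.

Triangulate each cell without adding vertices. Volumes and solid angles are additive, so \eqref{main} shows that the density in the cell is at least $\vartheta_n(R)$.

Now let $W$ be $\Sp^n$ or a closed manifold $\HH^n/\Gamma$, covered by $m$ balls. In the second case we lift the centers to $\HH^n$. The group $\Gamma$ permutes the cells freely, since it is discrete and torsion free. Add the inequalities for one cell from each orbit. The angles around each center sum to $1$, and therefore
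\begin{equation}\label{count}
m\geq\PP(S_R)\,|W| .
\end{equation}
This is the required bound on the density.

Suppose that equality holds in \eqref{count}. Then every simplex of every triangulation is congruent to $S_R$. Two regular simplices that are inscribed in the same sphere and share a facet must coincide, because $e_0+\cdots+e_n=0$ for each of them. So every Delaunay cell is a single copy of $S_R$. This completes the proof of Theorem \ref{thm hyp}.

The regular $600$-cell tiles $\Sp^3$ by regular tetrahedra of edge $\pi/5$ and has $120$ vertices. By \eqref{gammaR}, the circumradius $R_0$ of these tetrahedra satisfies
$$
\sin^2R_0=\frac34\Big(1-\cos\frac\pi5\Big)=\frac{3(3-\sqrt5)}{16}<\frac14 .
$$
Counting angles gives $\PP(S_{R_0})|\Sp^3|=120$. By \eqref{count} and Proposition \ref{prop monotone}(a), a covering by caps of radius $R<R_0$ needs more than $120$ caps. If $120$ caps of radius $R_0$ cover $\Sp^3$, then all the Delaunay cells are copies of $S_{R_0}$. Adjacent cells are mirror images in their common facet, so one cell determines the tiling, which is that of the $600$-cell. This proves Theorem \ref{thm sph}.

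\begin{remark}
The bounds grow linearly with $n$, uniformly in the radius. Let $S^e$ be the Euclidean limit of $S_R$. Let $F\subset\RR^{n-1}$ be a facet of $S^e$, centered at the origin, and put $b=1+1/n$ and $c=\cs R$. By \eqref{vertices}, the tangent cone at a vertex of $S_R$ is the cone of height $cb$ over $F$. Since $|S^e|=b|F|/n$, we get
$$
\vartheta_n(R)=\frac{(n+1)|S^e|}{c^{\,n-1}|S_R|}\left(n\int_0^R\sn^{n-1}t\,dt\right)\frac1{|F|}\int_F\Big(b^2+\frac{|y|^2}{c^2}\Big)^{-n/2}dy .
$$
The mean of $|y|^2$ on $F$ is $(n-1)/n^2$. By Jensen's inequality, the last average is at least $e^{-1-1/(2c^2)}$.

On the sphere, \eqref{klein} gives $|S_R|\leq\tan^nR\,|S^e|$, and the middle factor is at least $\sin^nR$. Thus
$$
\vartheta_n(R)\geq\frac{\sqrt3}{2}e^{-5/3}(n+1)>\frac{n+1}{7}\qquad\text{for }R\leq\pi/6 .
$$
In $\HH^n$ we have $|S_R|\leq\tanh^nR\,|S_\infty|$, and the middle factor is at least $\sinh^nR/c$. Thus $\vartheta_n(R)\geq e^{-3/2}(n+1)|S^e|/|S_\infty|$ for every $R$. This lower bound is asymptotic to $n/e^2$, by Milnor's formula $|S_\infty|\sim e\sqrt n/n!$ \cite{Mil}.
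\end{remark}

To prove Theorem \ref{thm horo}, we run the flow backwards. Consider an ideal simplex $T_\infty$ and a point $o\in\HH^n$. Let $e_0,\ldots,e_n$ be the directions from $o$ to the vertices. Given a horoball centered at a vertex, its \emph{sector} is the part swept out by the geodesics that issue from that vertex and meet $T_\infty$. Let $V_i$ be the volume of the sector of the horoball at the $i$th vertex whose boundary passes through $o$.

Let $T_r$ be the simplex \eqref{vertices}. By \eqref{klein} and monotone convergence, $|T_r|\to|T_\infty|$ as $r\to\infty$. The cone of $T_r$ at $v_i$ cuts a piece of area $\alpha_i|\partial B_r|$ out of the sphere of radius $r$ about $v_i$. This sphere passes through $o$, and the piece converges to the compact piece of horosphere that bounds the $i$th sector. The latter has area $(n-1)V_i$. Since $|B_r|/|\partial B_r|\to1/(n-1)$, it follows that $\alpha_i|B_r|\to V_i$.

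Applied to regular simplices, this shows that $\vartheta_n(\infty)$ exists. In general, \eqref{main} gives
\begin{equation}\label{ideal}
V_0+\cdots+V_n\geq\vartheta_n(\infty)\,|T_\infty| .
\end{equation}

Now take a periodic horoball covering. Write each horoball as $\{x:(x,v)\leq1\}$, with $v$ on the future light cone. By the theorem of Epstein and Penner \cite{EP}, the facets of the convex hull of these vectors project to a $\Gamma$-invariant tiling of $\HH^n$ by ideal polyhedra, with finitely many orbits. Each facet lies in a hyperplane $\{(o,\cdot)=\lambda\}$ with $o\in\HH^n$, and $(o,v)\geq\lambda$ for all the vectors $v$.

The point $o$ is covered, so $\lambda\leq1$. Hence the horoballs at the vertices of the corresponding polyhedron all contain $o$. Triangulate the polyhedron without adding vertices and apply \eqref{ideal} to each simplex. Then sum over one polyhedron from each orbit. The sectors tile the quotients $H_a/\Gamma_a$, and we obtain
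$$
\sum_a|H_a/\Gamma_a|\geq\vartheta_n(\infty)\,|W| .
$$

For $n=3$, place $S_\infty$ in the upper half-space, with one vertex at infinity and the others on the unit circle. Its center then has height $\sqrt2$, and the triangle under it has area $3\sqrt3/4$. So each of the four sectors through the center has volume $3\sqrt3/16$, which gives the stated value of $\vartheta_3(\infty)$.

These four horoballs cover $S_\infty$. Indeed, let $o$ be the center and let $v_i$ be their null vectors, so that $(o,v_i)=1$. A point of $S_\infty$ has the form $x=\sum t_iv_i$ with $t_i\geq0$. Then $\sum t_i=(x,o)\geq1$ and $\sum t_i(x,v_i)=1$, so $(x,v_i)\leq1$ for some $i$. The tiling by regular ideal tetrahedra therefore gives a covering of density $\vartheta_3(\infty)$. It is periodic, with $W$ the complement of the figure-eight knot.

Finally, by Theorem \ref{thm hyp} and Proposition \ref{prop theta3}, a periodic covering of $\HH^3$ by balls of radius $R$ has density at least $\vartheta_3(R)>\vartheta_3(\infty)$. This proves Theorem \ref{thm horo}.

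It remains to prove Theorem \ref{thm pack}. The barycentric subdivision cuts the regular simplex of edge $2r$ into congruent orthoschemes $P_0\ldots P_n$, where $P_j$ is the center of a $j$-dimensional face. Formula \eqref{gammaR}, applied to that face, gives
$$
\sn\operatorname{dist}(P_0,P_j)=\sqrt{\frac{2j}{j+1}}\;\sn r .
$$
Divide all lengths by $\sn r$. The orthoscheme then has curvature $K=\epsilon\sn^2r$ and parameters $a_j=\sqrt{2j/(j+1)}$, which do not depend on $r$. The ball of radius $r$ about $P_0$ becomes the set $\{s\leq1\}$, and it touches the opposite facet at $P_1$. Hence
$$
\frac1{\sigma_n(r)}=1+\frac{\int_1^{a_n}f(s)\,ds}{\int_0^1f(s)\,ds}.
$$
By Proposition \ref{prop ortho}, the right-hand side is strictly increasing in $K$. As $r$ grows, $K$ decreases in $\HH^n$ and increases in $\Sp^n$, and Theorem \ref{thm pack} follows.

\end{document}
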